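# The fibers of the Langlands parametrization and the cohomology of moduli spaces of local $G$-shtukas

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a split reductive group over a local function field of arbitrary characteristic. Let $\varphi$ be an elliptic parameter in the image of the parametrization of Genestier–Lafforgue and Fargues–Scholze. We show that the entire fiber over $\varphi$, taken over all extended pure inner forms of $G$, is a single $L$-packet: the Hecke operators put it in bijection with the irreducible representations of the centralizer of $\varphi$. We deduce Kottwitz's conjecture for the $\varphi$-part of the cohomology of the towers of local $G$-shtukas, with the action of the Weil group. The proof is an induction by cyclic base change, which may be wildly ramified.

Soit $G$ un groupe réductif déployé sur un corps local de caractéristique positive. Nous montrons que toute fibre non vide de la paramétrisation de Langlands au-dessus d'un paramètre elliptique est un seul $L$-paquet. Nous en déduisons, pour ces paramètres, la conjecture de Kottwitz pour les espaces de $G$-chtoucas locaux.

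## 1. Introduction

Hartl and Viehmann [HV] constructed towers of moduli spaces of bounded local $G$-shtukas over $F=\mathbb F_q((z))$ and suggested that their cohomology realizes local Langlands correspondences. The precise form of this expectation is the conjecture of Kottwitz [RV, §7], whose formulation presupposes the correspondence. For general $G$ one has only a map from irreducible representations to semisimple parameters. It was constructed by Genestier and Lafforgue [GL] and by Fargues and Scholze [FS], and the two constructions agree by [LH1]. The main obstacle to the conjecture is that little is known about the fibers of this map.

In this article we determine the non-empty fibers over elliptic parameters, for all split groups and in every characteristic $p$. Let $G$ be split, connected and reductive over $F$, with dual group $\hat G$ over $\overline{\mathbb Q}_\ell\cong\mathbb C$, where $\ell\ne p$. For $b\in B(G)$ let $J_b$ be its $\sigma$-centralizer.

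**Definition 1.1.** Let $\varphi\colon W_F\to\hat G$ be a semisimple parameter with centralizer $S_\varphi$. It is *elliptic* if $S_\varphi/Z(\hat G)$ is finite. The *fiber* $\Pi_\varphi$ is the set of all pairs $(b,\pi)$, where $b\in B(G)$ is basic and $\pi$ is an irreducible smooth representation of $J_b(F)$ with parameter $\varphi$.

Let $\varphi$ be elliptic with $\Pi_\varphi\neq\emptyset$, and fix a Whittaker datum. In Theorems 9.1 and 10.1 we prove that exactly one generic representation $\pi_1$ of $G(F)$ has parameter $\varphi$, and that the spectral action on $\pi_1$ gives a bijection
$$\operatorname{Irr}(S_\varphi)\xrightarrow{\ \sim\ }\Pi_\varphi,\qquad \delta\longmapsto(b_\delta,\pi_\delta).$$
In particular, the parametrization is injective on generic representations with elliptic parameter. For any bound $\mu$, the $\pi_\varepsilon$-part of the intersection cohomology of the tower attached to $(b_\varepsilon,\mu)$ lies in the middle degree. As a representation of $G(F)\times W_F$ it equals
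$$\bigoplus_{\delta\,:\,b_\delta=1}\pi_\delta\boxtimes\operatorname{Hom}_{S_\varphi}\bigl(\delta,\ \varepsilon\otimes(r_\mu\circ\varphi)\bigr).$$
We do not prove that every elliptic parameter occurs, and we do not treat discrete parameters with non-trivial monodromy.

For $\mathrm{GL}_n$ these results are due to Laumon, Rapoport and Stuhler [LRS], Boyer [Bo], Hausberger [Hau], and Anschütz and Le Bras [AL]. Over $p$-adic fields, Hansen, Kaletha and Weinstein [HKW] proved the formula without the Weil group action, assuming the refined correspondence. Fu [Fu] and Kazhdan and Varshavsky [KV] used their work to construct stable characters inside the fibers. If $p$ does not divide the order of the Weyl group, there is an explicit correspondence [Ta], and Cotner and Feng [CF] computed the parametrization on inertia and showed that its fibers are finite. Under the same restriction, Beuzart-Plessis, Harris and Thorne [BHT] deduced surjectivity from a hypothesis on the twisted trace formula. For small $p$ no classification of supercuspidal representations is available, and we use none.

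We argue by induction on the image of $\varphi$. Induction by base change goes back to Henniart [He1] and Scholze [Sc1] for $\mathrm{GL}_n$, and is used in [BHT] together with a global multiplicity one theorem. In place of multiplicity one we use that automorphic forms are eigenvectors for the local Hecke operators. This forces all global twisted traces with local parameter $\varphi$ to be multiples of one twisted character. It follows that the fiber is a single Hecke orbit, parametrized by projective representations of a subgroup $H\subset S_\varphi$. It also follows that the stable character of the orbit transfers to that twisted character up to a constant $c$. Euler–Poincaré pairings give $|c|^2=[S_\varphi:H]$, while Whittaker multiplicities show that $1/c$ is a positive integer. Hence $c=1$ and $H=S_\varphi$.

## 2. Hecke operators

We fix a Borel subgroup $B=TN$ and a non-degenerate character $\psi$ of $N(F)$. *Generic* means $\psi$-generic. We work with $\overline{\mathbb Q}_\ell$-sheaves on $\mathrm{Bun}_G$, in the six functor formalism of [Sc2] that is used in [LH2]. Let $j$ be the inclusion of the stratum of the trivial bundle. We identify a smooth representation of $G(F)$ with its extension by zero along $j$.

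For $V\in\operatorname{Rep}\hat G^I$ there is a Hecke operator $T_V$ with an action of $W_F^I$, compatible with fusion. These operators extend to an action of the perfect complexes on the stack $\mathrm{Par}$ of parameters [FS, IX.2, X.1]. The resulting parametrization is compatible with twisting, contragredients, parabolic induction and restriction along $G_{\rm sc}\to G$, also on the level of Bernstein centers [FS, IX.5–IX.7]. It is independent of $\ell$ [Sc2]. It is compatible with the global excursion operators of [La] by [LH1].

An *excursion morphism* is a composite $V\to V'\otimes U\to V'\otimes U\to V'$. Here $U\in\operatorname{Rep}\hat G^I$, the outer maps are $\hat G$-linear, and the middle one is the action of an element of $W_F^I$. By the Peter–Weyl theorem, excursion morphisms span the morphisms between tautological bundles on each connected component of $\mathrm{Par}$.

**Definition 2.1.** A semisimple parameter $\varphi$ is *regular* if its image in $\hat G_{\rm ad}$ is finite and $A:=S_\varphi^\circ$ is a torus. We then write $S=S_\varphi$, $\bar S=S/AZ(\hat G)$ and $\mathfrak a=\operatorname{Lie}A$. We let $\mathcal O$ be the completed local ring of $A$ at $1$, and $\mathfrak z=\mathcal O^S$.

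Elliptic parameters are regular. For regular $\varphi$ the map $[A/S]\to\mathrm{Par}$, $a\mapsto\varphi\cdot a^{\deg}$, is étale at $1$. Let $Z$ be the ring of functions on the component of $\varphi$. By Luna's fundamental lemma, $\mathfrak z$ is the completion of $Z$ at $\varphi$, and the base change of the component to $\mathfrak z$ is $[\operatorname{Spec}\mathcal O/S]$.

For $\delta\in\operatorname{Rep}S$, the bundle $\delta\otimes\mathcal O$ is therefore cut out of a tautological bundle $V$ by an idempotent $e_\delta$ which is a $\mathfrak z$-linear combination of excursion morphisms. If the action of $Z$ on a sheaf $X$ is extended to $\mathfrak z$, we put
$$\mathrm{Act}_\delta X:=e_\delta T_VX.$$
This is monoidal in $\delta$, and $\mathrm{Act}_{\delta^\vee}$ is left and right adjoint to $\mathrm{Act}_\delta$.

Let $\mathcal R_\varphi$ be the category of smooth $\mathfrak z[G(F)]$-modules on which the functions on $\mathrm{Par}$ act through $\mathfrak z$. The center of each Bernstein block is finite over these functions. Hence the simple objects of $\mathcal R_\varphi$ are the irreducible representations with parameter $\varphi$, and they have projective covers, which generate $\mathcal R_\varphi$.

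Suppose that $\varphi$ is elliptic. Then sheaves with parameter $\varphi$ are supported on the basic strata and have supercuspidal stalks [FS, X.2]. So $\mathrm{Act}_\delta$ preserves the sheaves supported on $j$ whenever $\delta\in\operatorname{Rep}\bar S$. Moreover $\mathcal R_\varphi$ is a product of copies of the category of $\mathcal O$-modules. The projective cover of $\pi$ is its twist by the universal unramified character with values in $\mathcal O$.

**Definition 2.2.** For elliptic $\varphi$ we let $\mathrm P(G,\varphi)$ be the following assertion. If $\mathcal R_\varphi\ne0$, then for every $\psi$ it has exactly one generic simple object $\pi_1$, and $\delta\mapsto\mathrm{Act}_\delta\pi_1$ is a bijection from $\operatorname{Irr}(\bar S)$ to the simple objects of $\mathcal R_\varphi$.

Now let $G$ be semisimple and simply connected, and let $\varphi$ be regular. Then $\hat M:=Z_{\hat G}(A)$ is a Levi subgroup with center $A$, and $\varphi$ factors through an elliptic parameter $\varphi_M$ of $M$. Its centralizer is $S_M=Z_S(A)$. Let $i$ be normalized induction from a parabolic subgroup $P$ with Levi factor $M$. The filtration in the next proof is well known; compare [Ham] and [Han, §1.5].

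**Lemma 2.3.** *For $\delta\in\operatorname{Rep}\bar S$ and $Y\in\mathcal R_{\varphi_M}$ there is a $\mathfrak z$-linear isomorphism $\mathrm{Act}_\delta\,i(Y)\cong i(\mathrm{Act}_{\delta|S_M}Y)$.*

*Proof.* Let $\mathrm{Eis}$ be $*$-pullback and $!$-pushforward along $\mathrm{Bun}_M\leftarrow\mathrm{Bun}_P\to\mathrm{Bun}_G$, with its usual normalization, so that $\mathrm{Eis}(Y)=i(Y)$. A $P$-reduction extends uniquely across a modification. The pullback of the Hecke stack of $G$ to $\mathrm{Bun}_P$ is therefore stratified by the degree of the modified reduction, and the strata are unions of components of the Hecke stack of $P$. The latter maps to $\mathrm{Hck}_M\times_{\mathrm{Bun}_M}\mathrm{Bun}_P$ with semi-infinite orbits as fibers.

We apply the compatibility of the Satake equivalence with constant terms, as in the proof of [FS, IX.7.2]. It gives a finite filtration of $T_V\mathrm{Eis}(Y)$ with graded pieces $\mathrm{Eis}(T_{V_n}Y)$, where $V=\bigoplus V_n$ is the grading by a cocharacter of $A$ defining $\hat P$. The filtration is functorial, $W_F^I$-equivariant and compatible with fusion. Hence an excursion morphism preserves it and induces on the graded pieces the corresponding morphism for $M$.

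Write $e_\delta$ as a combination of excursion morphisms and take the colimit along this endomorphism. We obtain a filtration of $\mathrm{Act}_\delta\,i(Y)$ with graded pieces $\mathrm{Eis}(\mathrm{Act}_{\delta_n}Y)$. As $A$ acts trivially on $\delta$, only $n=0$ occurs. ∎

## 3. Global shtukas

In this section $K$ is a global function field and $G$ is split. Let $\bigoplus_\sigma\mathfrak A_\sigma$ be V. Lafforgue's decomposition [La] of the cusp forms with central character of finite order. We call $\sigma$ *dense* if its image in $\hat G_{\rm ad}$ is Zariski dense. A dense $\sigma$ is determined by its Frobenius classes at a set of places of density one [BHKT, Proposition 6.4]. Thus $\mathfrak A_\sigma$ is a Hecke eigenspace.

There are finitely many conjugacy classes of connected semisimple subgroups of $\hat G_{\rm ad}$. We fix a proper closed subset $\mathcal Y\subset\hat G_{\rm ad}/\!/\hat G_{\rm ad}$ containing the images of all those of smaller rank.

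**Lemma 3.1.** *Let $\Pi\subset\mathfrak A_\sigma$ be irreducible. Assume that, after projection to $\hat G_{\rm ad}$,*

*(i) the parameter of some $\Pi_v$ has finite image,*

*(ii) the parameter of some $\Pi_{x_1}$ is unramified and close enough to that of the Steinberg representation, where the bound depends only on $G$ and $x_1$,*

*(iii) some $\Pi_{x_2}$ is unramified with Satake parameter outside $\mathcal Y$.*

*Then $\sigma$ is dense.*

*Proof.* By (i) the constituents of $\operatorname{Ad}\sigma$ have determinants of finite order. So they are pure of weight zero by L. Lafforgue's theorem. By Deligne's theorem the Weil–Deligne representation at $x_1$ is pure, and in particular its Frobenius weights are integers. By (ii) they are those of the Steinberg parameter. Purity then forces the monodromy operator at $x_1$ to be regular nilpotent.

The Zariski closure $H\subset\hat G_{\rm ad}$ of the image is thus reductive and contains a principal $\mathfrak{sl}_2$. All of these in $H^\circ$ are $H^\circ$-conjugate, and they have trivial centralizer in $\hat G_{\rm ad}$. So $H$ is connected with trivial center. It has maximal rank by (iii), whence $H=\hat G_{\rm ad}$. ∎

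The next argument is a variant of one in [GHS].

**Lemma 3.2.** *Let supercuspidal representations be given at finitely many places, with parameters of finite image in $\hat G_{\rm ad}$. Up to unramified twist, they are local components of an irreducible $\Pi\subset\mathfrak A_\sigma$ with $\sigma$ dense.*

*Proof.* Let $f=\bigotimes f_x$, where $f_x$ is a non-zero test function in the given Bernstein block at the given places. At all other places $f_x$ is the characteristic function of a compact open subgroup. We take an Iwahori subgroup at $x_1$, a small subgroup $U$ at an auxiliary place, and hyperspecial subgroups elsewhere.

The Poincaré series $P$ of $f$ is cuspidal. Let $h$ lie in the tensor product of the centers of the Hecke algebras at $x_1$ and $x_2$. Then
$$\langle hP,P\rangle=\sum_{\gamma\in G(K)}(f*h*f^*)(\gamma),$$
and only $\gamma=1$ contributes if $U$ is small. So the normalized spectral measure of $P$ at $(x_1,x_2)$ converges weakly to the Plancherel measure as $U$ shrinks. The latter gives positive mass to the open set defined by (ii) and (iii). ∎

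Let $H^n_{I,V}$ be the compactly supported intersection cohomology of the stack of global shtukas of some level, so that $H^0_\emptyset$ is the space of compactly supported automorphic functions. We always assume that the diagonal $Z(\hat G)$ acts trivially on $V$.

**Proposition 3.3.** *Let $\sigma$ be dense, and let $\mathfrak m$ be its maximal ideal in the unramified Hecke algebra.*

*(a) We have $H^n_{I,V}/\mathfrak m=0$ for $n\ne0$. In the limit over all levels, $H^0_{I,V}/\mathfrak m=\mathfrak A_\sigma\otimes V$ compatibly with fusion, where $W_K^I$ acts on $V$ through $\sigma$.*

*(b) Suppose that $K/K_0$ is Galois, that $\sigma$ extends to $\sigma_0$ over $K_0$, and that $t\in W_{K_0}$ has image $\theta\in\operatorname{Gal}(K/K_0)$. Then $t$ acts on $\mathfrak A_\sigma\otimes V$, by transport of structure, as $\theta\otimes\sigma_0(t)$.*

*Proof.* This is the argument of [LZ]. At finite level $H^n_{I,V}/\mathfrak m$ is finite-dimensional and carries an action of $W_K^I$, and the Hecke operators are excursion operators [Xu]. By [LZ] the system is of the form $(\mathcal M\otimes V)^{\hat G}$ for a $\hat G$-equivariant module $\mathcal M$ on $\operatorname{Hom}(W_K,\hat G)$.

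The points of the support of $\mathcal M$ have the Frobenius classes of $\sigma$. So the support is the orbit of $\sigma$, whose stabilizer is $Z(\hat G)$. The projection to $\hat G/\hat G_{\rm der}$ is prescribed by $\mathfrak m$. The first cohomology of the Weil group of the open curve with coefficients in $\hat{\mathfrak g}_{\rm der}$ vanishes for reasons of weight. Hence the support is reduced, and $H^n_{I,V}/\mathfrak m=(H^n_\emptyset/\mathfrak m)\otimes V$.

An $\mathfrak m$-eigenfunction with a non-zero proper constant term would have the Satake parameters of a cusp form on a proper Levi subgroup. This contradicts density, so $H^0_\emptyset/\mathfrak m=\mathfrak A_\sigma$. This proves (a). The two operators in (b) differ by an automorphism of the system that is the identity on $H_\emptyset^0/\mathfrak m$. So they agree. ∎

We use the following result of Li-Huerta [LH2, Theorems B and E]. For a finite set of places there is a sheaf $\mathcal I$ on the product of the local stacks $\mathrm{Bun}_G$, with Hecke action at the other places, whose restrictions to basic strata lie in degree $0$. The cohomology groups of $j^*T_V\mathcal I$ are the $H^n_{I,V}$ at infinite level, naturally in $(I,V)$ and equivariantly for the local Weil groups.

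**Corollary 3.4.** *Let $G$ be semisimple and simply connected, let $\varphi$ be regular, and let $\delta$ range over $\operatorname{Rep}\bar S$.*

*(a) If $\varphi$ is elliptic, the $\mathrm{Act}_\delta$ are exact endofunctors of $\mathcal R_\varphi$.*

*(b) Assume that the $\mathrm{Act}_\delta$ are exact endofunctors of $\mathcal R_\varphi$, and let $\sigma$ be dense with $\sigma|_{W_{K_v}}=\varphi$. Then $\mathrm{Act}_\delta\mathfrak A_\sigma\cong\mathfrak A_\sigma\otimes\delta$, equivariantly for $G(\mathbb A)$ and for those automorphisms in Proposition 3.3(b) that fix $v$.*

*Proof.* In both cases $\mathrm{Act}_{\delta^\vee}$ preserves the sheaves supported on $j$. By adjunction $\mathrm{Act}_\delta$ commutes with $j^*$. So the cohomology groups of $\mathrm{Act}_\delta(H^0_\emptyset\otimes_Z\mathfrak z)$ are the $e_\delta(H^n_{V}\otimes_Z\mathfrak z)$. Dividing by $\mathfrak m$ gives (b).

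In (a) we have $H^0_\emptyset\otimes_Z\mathfrak z=\bigoplus_\pi\pi\otimes\mathrm{Mult}(\pi)$. For a given $\pi$, Lemma 3.2 provides an $\mathfrak m$ with $\mathrm{Mult}(\pi)/\mathfrak m\ne0$. By Proposition 3.3(a), $\mathrm{Act}_\delta\pi$ lies in degree $0$. ∎

## 4. Parameters of supercuspidal representations

**Proposition 4.1.** *Let $\tau$ be a supercuspidal representation of $G(F)$ whose parameter $\varphi$ has finite image in $\hat G_{\rm ad}$. Then $\varphi$ is elliptic.*

*Proof.* We use the dimension count of the Taylor–Wiles method, as set up for $\hat G$ in [BHKT]. By restriction we may assume that $G$ is semisimple and simply connected, of rank $r$ and with Weyl group $W$. Let $\rho$ be the rank of $S_\varphi$. We must show that $\rho=0$.

Globalize $\tau$ at a place $v$ by Lemma 3.2. Fix a level that is hyperspecial outside a finite set $\Sigma\ni v$ and pro-$p$ at one place. The integer $\rho$ does not depend on $\ell$. By Larsen's theorem, see [BHKT, §6], we may therefore take $\ell$ arbitrarily large and such that the image of $\bar\sigma$ lies between the image of $\hat G_{\rm sc}(\mathbb F_\ell)$ and $\hat G(\mathbb F_\ell)$. We also arrange that the projector $e_\tau$ onto $\tau$ at our level is $\ell$-integral. Let $\Lambda$ be the ring of integers of a large finite extension of $\mathbb Q_\ell$.

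By [BHKT, §5] there is an integer $h$ such that for every $n$ there is a set $\mathcal Q$ of $h$ places with the following properties. For $y\in\mathcal Q$ we have $q_y\equiv1\bmod\ell^n$, and $\bar\sigma(\mathrm{Frob}_y)$ is strongly regular. Moreover, no non-zero class in $H^1(\Gamma_{K,\Sigma},\hat{\mathfrak g}^\vee(1))$ vanishes at all $y\in\mathcal Q$.

Consider the deformation ring of $\bar\sigma$ with ramification in $\Sigma\cup\mathcal Q$ and framings at $\Sigma$. By the Greenberg–Wiles formula it is generated by $rh$ elements over the completed tensor product of the local framed deformation rings at $\Sigma$. Each of these has relative dimension $\dim\hat G$ [FS, VIII.1.3].

At $v$ we pass to the $\Lambda$-flat quotient on which all invariant functions take their values at $\varphi$. The parameters with semisimplification $\varphi$ are the conjugates of $\varphi\cdot u^{\deg}$ with $u\in S_\varphi$ unipotent. So this quotient has relative dimension at most $\dim\hat G-\rho$. Adjoining $rh$ variables to the tensor product, we obtain a complete local ring $C$, independent of $n$, with
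$$\dim C\le1+g+rh-\rho,\qquad g:=|\Sigma|\dim\hat G .$$

Let $\Delta$ be the $\ell$-part of $\prod_{y\in\mathcal Q}T(k_y)$. Take the $\Lambda$-valued automorphic forms in the image of $e_\tau$ whose level at $\mathcal Q$ is the kernel of the map from the Iwahori subgroups to $\Delta$. Localize at $\bar\sigma$, adjoin the $g$ framing variables, and call the result $M_n$. It has three properties.

1. It is a $C$-module, by [La, §13], [BHKT, §4] and local-global compatibility.
2. It is free over $\Lambda[\Delta][[t_1,\dots,t_g]]$, because all stabilizers are $p$-groups. Its rank $a>0$ is independent of $n$. Indeed, the forms of Iwahori level that occur have irreducible unramified principal series at $\mathcal Q$, so $a$ is $|W|^h$ times the rank at the original level.
3. Each element of $\Delta$ coming from one place $y$ satisfies a monic equation of degree $|W|$ over $C$. This is because the symmetric functions of its Weyl conjugates act as local excursion operators.

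So $M_n$ is generated over $C$ by a bounded number of elements. If $\mathfrak n$ is the maximal ideal of $\Lambda[\Delta][[t_1,\dots,t_g]]$, then $\mathfrak m_C^aM_n\subset\mathfrak nM_n$. For $n\ge k$ we get
$$\binom{k+g+rh}{1+g+rh}\le\operatorname{length}M_n/\mathfrak n^k\le\operatorname{length}M_n/\mathfrak m_C^{ak}=O(k^{\dim C}),$$
with a constant independent of $n$. Letting $k\to\infty$ gives $\rho=0$. ∎

## 5. Restriction and parabolic induction

**Lemma 5.1.** *Let $\varphi$ be elliptic, with projection $\varphi_{\rm ad}$ to $\hat G_{\rm ad}$. Then $\mathrm P(G_{\rm sc},\varphi_{\rm ad})$ implies $\mathrm P(G,\varphi)$.*

*Proof.* Let $S'$ be the centralizer of $\varphi_{\rm ad}$. Then $S'/\bar S$ is the group $X(\varphi)$ of those $\eta\colon W_F\to Z(\hat G)$ with $\eta\varphi\cong\varphi$. We view each $\eta$ as a character of $G(F)/G_{\rm sc}(F)$.

The affine Grassmannian of $G_{\rm sc}$ is the neutral component of that of $G$. So restriction to $G_{\rm sc}(F)$ commutes with $\mathrm{Act}_\delta$ for $\delta\in\operatorname{Rep}S'$, by proper base change. In particular $\operatorname{Rep}\bar S$ acts on $\mathcal R_\varphi$ by exact functors.

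Let $\pi$ be simple in $\mathcal R_\varphi$. Its restriction is semisimple of finite length [He2], say $\bigoplus m_\delta\,\mathrm{Act}_\delta\pi_1'$, where $\pi_1'$ is the generic member for $G_{\rm sc}$. By adjunction, $m_\delta$ is the number of generic constituents of $\mathrm{Act}_{\delta^\vee}\pi$. Hence $\pi$ occurs in $\mathrm{Act}_\delta$ of a generic representation for some $\delta$.

Now let $\pi$ be generic, and let $X(\pi)\subset X(\varphi)$ be its group of self-twists. Then $m_\delta\ge\dim\operatorname{Hom}(\pi,\mathrm{Act}_{\delta^\vee}\pi)\ge\dim\delta^{\bar S}$. Clifford theory gives
$$|X(\pi)|=\sum m_\delta^2\ge\sum(\dim\delta^{\bar S})^2=|X(\varphi)|.$$
So equality holds throughout. Therefore $\varepsilon\mapsto\mathrm{Act}_\varepsilon\pi$ is fully faithful on $\operatorname{Rep}\bar S$, and $X(\pi)=X(\varphi)$. Any other generic simple object also contains $\pi_1'$. It is thus a twist of $\pi$ by an element of $X(\varphi)$, and so it is isomorphic to $\pi$. ∎

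From now until the end of Section 8, the group $G$ is semisimple and simply connected.

**Proposition 5.2.** *Let $\varphi$ be regular with $\mathcal R_\varphi\ne0$, and assume $\mathrm P(M,\varphi_M)$.*

*(a) The category $\operatorname{Rep}\bar S$ acts on $\mathcal R_\varphi$ by exact functors, and there is exactly one generic simple object $\pi_1$.*

*(b) The functor $\Phi\colon\delta\mapsto\mathrm{Act}_\delta\pi_1$ is an equivalence from $\operatorname{Rep}\bar S$ to the semisimple objects of finite length in $\mathcal R_\varphi$.*

*(c) There are natural isomorphisms $\operatorname{Ext}^n_{G(F)}(\Phi\delta,\Phi\delta')\cong(\wedge^n\mathfrak a\otimes\operatorname{Hom}(\delta,\delta'))^{\bar S}$.*

*Proof.* Let $\tau_\varepsilon$, for $\varepsilon\in\operatorname{Irr}(S_M/A)$, be the simple objects of $\mathcal R_{\varphi_M}$, and let $Q_\varepsilon=\mathrm{Act}_\varepsilon Q_1$ be their projective covers.

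By Proposition 4.1, the cuspidal support of a simple object of $\mathcal R_\varphi$ has an elliptic parameter. The connected center of its dual Levi subgroup is then a maximal torus of $S$, that is, $A$. So every simple object is a constituent of some $i(\tau_\varepsilon)$. These representations are unitary, hence semisimple. By second adjointness the $i(Q_\varepsilon)$ are projective, and they generate $\mathcal R_\varphi$.

By Lemma 2.3, $\mathrm{Act}_\delta$ preserves the projective objects and the semisimple objects of finite length. Having adjoints on both sides, it is an exact endofunctor. We choose the Whittaker datum on $M$ according to Rodier's heredity theorem. Then $i(\tau_\varepsilon)$ has exactly one generic constituent if $\varepsilon=1$, and none otherwise. This proves (a).

Let $Q$ be the projective cover of $\pi_1$. It is a direct summand of $i(Q_1)$. By heredity, $\operatorname{Hom}(Q,iQ_\varepsilon)$ is free of rank one over $\mathcal O$ for $\varepsilon=1$, and is zero otherwise.

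The group $R=S/S_M$ is the stabilizer of $\varphi_M$ in the Weyl group of $M$, and $\mathcal O$ has rank $|R|$ over $\mathfrak z$. For $w\in R$ the representation $i(w\tau_1)\cong i(\tau_1)$ is generic, so $w\tau_1\cong\tau_1$. By the geometric lemma, $\operatorname{End}(iQ_1)$ has rank $|R|^2$ over $\mathfrak z$, whereas $\operatorname{Hom}(Q,iQ_1)$ has rank $|R|$. Over the fraction field of $\mathfrak z$ the representation $iQ_1$ is semisimple and isotypic, by generic irreducibility. Over that field it is therefore isomorphic to $Q^{\oplus|R|}$. With Lemma 2.3 we conclude that $\operatorname{Hom}(Q,\mathrm{Act}_\delta Q)$ is a finite torsion free $\mathfrak z$-module of rank $\dim\delta^{S_M}$.

Take for $\delta$ the algebra of functions on $\bar S$. Then $\operatorname{Hom}(Q,\mathrm{Act}_\delta Q)$ is an algebra over $(\delta\otimes\mathcal O)^{\bar S}=\mathcal O$. It is finite and torsion free over $\mathfrak z$, of the same rank $|R|$ as $\mathcal O$. Since $\mathcal O$ is a normal domain, this algebra equals $\mathcal O$. Taking isotypic parts shows that $\delta\otimes\mathcal O\mapsto\mathrm{Act}_\delta Q$ is fully faithful on $\bar S$-equivariant bundles.

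In particular the $\mathrm{Act}_\delta Q$ for irreducible $\delta$ are indecomposable and pairwise non-isomorphic projectives. Their non-zero semisimple quotients $\Phi\delta$ are thus simple and pairwise non-isomorphic.

To see that there are no other simple objects, put $Y=\bigoplus\tau_\varepsilon^{\oplus\dim\varepsilon}$. By Lemma 2.3 and heredity, $\Phi\delta$ occurs $\dim\delta$ times in $i(Y)$. The geometric lemma and the Cauchy–Schwarz inequality give
$$\dim\operatorname{End}(iY)\le\sum_{w\in R}\dim\operatorname{Hom}(wY,Y)\le|R|\cdot|S_M/A|=\sum_\delta(\dim\delta)^2.$$
This proves (b).

For (c), the Koszul complex on $\mathfrak a^\vee$ resolves $\Phi\delta$ by objects $\mathrm{Act}_{\delta''}Q$. These have no higher $\operatorname{Ext}_{G(F)}$ into objects of finite length. By second adjointness this reduces to the same statement for the $Q_\varepsilon$, where it follows from the flatness of completion. ∎

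Let now $\varphi$ be elliptic over $F$, and let $E/F$ be cyclic of prime degree $d$ with generator $\theta$. Put $\varphi_E=\varphi|_{W_E}$, and let $S$, $A$, $\bar S$ and $M$ refer to $\varphi_E$. Through $\varphi$ the element $\theta$ acts on $S$, with finite fixed group $S_\varphi$. A reductive Lie algebra with a fixed point free automorphism is abelian, so $\varphi_E$ is regular.

Assume that Proposition 5.2 applies to $\varphi_E$, and take the $\theta$-invariant Whittaker character obtained from $\psi$ by the trace. By transport of structure, $\theta$ acts on the stacks $\mathrm{Bun}_G$ and $\mathrm{Par}$ for $E$, compatibly with the spectral action. The extension $\varphi$ makes $\varphi_E$ a fixed point, with the above action on $S$ and $\mathfrak a$. We let $\theta$ act on $\pi_1$ so that it fixes the Whittaker functional. Then $\Phi$ is $\theta$-equivariant.

Let $\widetilde\Pi:=\Phi(\mathbb C[\bar S])$, where $\theta$ acts on the regular representation through its action on $\bar S$. This is a unitary representation of $G(E)\rtimes\langle\theta\rangle$. Let $\widetilde\Theta$ be its character on $G(E)\theta$.

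**Proposition 5.3.** *(a) The trace of $\theta$ on the Whittaker coinvariants of $\widetilde\Pi$ is $1$.*

*(b) We have $\sum_n(-1)^n\operatorname{tr}\bigl(\theta\mid\operatorname{Ext}^n_{G(E)}(\widetilde\Pi,\widetilde\Pi)\bigr)=|S_\varphi|$.*

*(c) Let $L/K$ be cyclic of degree $d$ with $L_w/K_v=E/F$. Let $\sigma$ be dense over $K$ with $\sigma|_{W_F}\cong\varphi$. For every test function $\tilde f^w$ on $G(\mathbb A_L^w)$, the distribution $\tilde f_w\mapsto\operatorname{tr}(\tilde f_w\tilde f^w\theta\mid\mathfrak A_{\sigma|L})$ is a multiple of $\widetilde\Theta$.*

*Proof.* The Whittaker coinvariants are $\mathbb C[\bar S]^{\bar S}$, which gives (a).

The trace of $s\theta$ on $\mathbb C[\bar S]$ is $|\bar S^\theta|$ if $s\theta$ is conjugate to $\theta$, and is zero otherwise. By Proposition 5.2(c), the sum in (b) is $|\bar S^\theta|\det(1-\theta\mid\mathfrak a)=|\bar S^\theta||A^\theta|$. This equals $|S^\theta|$, because $1-\theta$ is surjective on $A$.

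For (c), write the invariants of $\mathfrak A_{\sigma|L}$ under a small $\theta$-stable level away from $w$ as $\Phi(\rho)$. The operator $\tilde f^w\theta$ corresponds to a $\theta$-semilinear endomorphism $u$ of $\rho$. The distribution in question depends only on the function $s\mapsto\operatorname{tr}(su\mid\rho)$, and does so linearly. Let $\delta$ be a representation of $\bar S\rtimes\langle\theta\rangle$. Corollary 3.4(b) gives
$$\operatorname{tr}(su\mid\rho)\operatorname{tr}(s\theta\mid\delta)=\operatorname{tr}(su\mid\rho)\operatorname{tr}(\theta\mid\delta)\qquad\text{for all }s\in\bar S.$$
Characters separate conjugacy classes. So $\operatorname{tr}(su\mid\rho)$ vanishes unless $s\theta$ is conjugate to $\theta$. It is therefore a multiple of $\operatorname{tr}(s\theta\mid\mathbb C[\bar S])$. ∎

## 6. Characters

In this section we supply the harmonic analysis that we need in small characteristic. We write $G_0=G(\mathcal O_F)$, and $D$ for the Weyl discriminant. *Elliptic* elements are regular semisimple by convention, and their centralizers get volume $1$. For supercuspidal $\pi$ let $f_\pi$ be a matrix coefficient of $\pi^\vee$ with $\operatorname{tr}\pi(f_\pi)=1$.

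**Lemma 6.1.** *The character $\Theta_\pi$ of a supercuspidal representation is locally integrable. These characters are linearly independent on the elliptic set.*

*Proof.* By Schur orthogonality, $\Theta_\pi=\sum_\lambda\Theta_\lambda$ as distributions. Here $\lambda$ runs over the dominant coweights,
$$\Theta_\lambda(\gamma)=\int_{G_0aG_0}h(x\gamma x^{-1})\,dx,\qquad a=\lambda(z)^{-1},$$
and $h$ is a cusp form that is invariant under conjugation by $G_0$. Fix a compact bi-$G_0$-invariant set $X$ containing the support of $h$. All constants below depend only on $h$ and $X$.

We claim that for small $c>0$ and large $|\lambda|$ we have $\Theta_\lambda(\gamma)=0$ for all $\gamma\in X$ with $|D(\gamma)|\ge q^{-c|\lambda|}$. Choose a simple root $\alpha$ with $\langle\alpha,\lambda\rangle$ maximal, and let $P=MU$ be the corresponding maximal parabolic subgroup. Let $U'\subset U(F)$ be the dilation of $U(\mathcal O_F)$ by a central element of $M$ of size about $q^{c'|\lambda|}$. If $c'$ is small, then $a^{-1}U'a\subset G_0$. So it suffices to show that
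$$\int_{U'}h(ugu^{-1})\,du=0$$
for each conjugate $g$ of $\gamma$ in $X\cap aXa^{-1}$.

Such a $g$ lies within $O(q^{-\langle\alpha,\lambda\rangle})$ of a bounded element $mn\in MU$. For small $c$ and $c'$, replacing $g$ by $mn$ changes neither the integral nor $|D|$. If $u\,mn\,u^{-1}\in X$, then the size of $u$ is bounded by a constant times a power of $|D(m)|^{-1}$. So $u\in U'$, provided that $c$ is small compared with $c'$. The integral therefore extends over all of $U(F)$. It is then a multiple of $\int_{U(F)}h(mu)\,du=0$. This proves the claim.

Next, $X\cap a^{-1}Xa$ is a union of a bounded number of cosets of $G_0\cap a^{-1}G_0a$. This group contains $B^-(\mathcal O_F)$, and its volume is the inverse of that of $G_0aG_0$.

For $y\in X$ the polynomial $b\mapsto D(yb)$ on $B^-$ is non-zero, because the closure of $B^-yB^-$ contains $B^-$. These polynomials form a compact family of bounded degree. So the proportion of $b\in B^-(\mathcal O_F)$ with $|D(yb)|<\epsilon$ is $O(\epsilon^\eta)$ for some $\eta>0$, uniformly in $y$. With the claim we get $\int_X|\Theta_\lambda|=O(q^{-c\eta|\lambda|})$. Thus the series converges in $L^1(X)$.

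The regular orbital integrals of the cusp form $f_\pi$ vanish off the elliptic set, and by the above they equal $\overline{\Theta}_\pi$ on it. Weyl's integration formula for $\Theta_{\pi'}(f_\pi)$ now shows that the characters are orthonormal on the elliptic set. ∎

Let $E/F$ be as before, or trivial. Let $\mathcal B$ be the building of $G(E)$, and let $\Pi$ be a representation of $G(E)\rtimes\langle\theta\rangle$ of finite length. Fix an integer $m$ larger than its depth. For a facet $\mathfrak f$ write $\Pi_{\mathfrak f}$ for the invariants under the Moy–Prasad group $G(E)_{\mathfrak f,m+}$.

The chain complex of $\mathcal B$ with coefficients $\Pi_{\mathfrak f}$ is a resolution of $\Pi$ [SS]. The chain complex of a convex subcomplex resolves the sum of its $\Pi_{\mathfrak f}$ [MS].

**Lemma 6.2.** *Let $\Pi$ be unitary, with twisted character $\Theta$. There is a test function $f_\Pi$ on $G(E)\theta$ with the following properties.*

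*(a) For all $\Pi'$ of finite length, $\operatorname{tr}(f_\Pi\mid\Pi')=\sum(-1)^n\operatorname{tr}(\theta\mid\operatorname{Ext}^n_{G(E)}(\Pi,\Pi'))$.*

*(b) If the norm of $g$ is regular semisimple, the orbital integral of $f_\Pi$ at $g\theta$ is $\overline{\Theta(g\theta)}$ when that norm is elliptic, and is zero otherwise.*

*Proof.* We follow [SS, III.4]. Let $f_\Pi$ be the alternating sum, over the faces $\mathfrak f$ of the standard alcove, of the complex conjugate of the character of $\Pi_{\mathfrak f}$ on $G(E)_{\mathfrak f}\theta$, divided by the volume of $G(E)_{\mathfrak f}$. The resolution gives (a).

Let $T'$ be the centralizer of $g\theta$, and put $t(\mathfrak f)=(-1)^{\dim\mathfrak f}\operatorname{tr}(g\theta\mid\Pi_{\mathfrak f})$. The group $T'(F)$ acts cocompactly on the fixed set $\mathcal B^{g\theta}$. The orbital integral is the complex conjugate of
$$\sum_{\mathfrak f\in\mathcal B^{g\theta}/T'(F)}t(\mathfrak f)/\operatorname{vol}T'(F)_{\mathfrak f}.$$
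We may assume that the fixed set is non-empty, as it is in the elliptic case.

Every element near $g\theta$ is conjugate, by an element near $1$, to $t'g\theta$ with $t'\in T'(F)$ near $1$. Such a $t'$ changes neither the fixed set nor the numbers $t(\mathfrak f)$. The Hopf trace formula thus shows that $\Theta$ is constant near $g\theta$, with value $\sum t(\mathfrak f)$. The sum is over the fixed facets in any sufficiently large finite convex subcomplex that is stable under $g\theta$ and under a fixed compact open subgroup.

In the elliptic case this proves (b). Otherwise, divide by the number of fundamental domains of $T'(F)$ in the subcomplex and let the subcomplex grow. The boundary terms are negligible, so the orbital integral is zero. ∎

Now let $\varphi$ be elliptic. By Corollary 3.4(a), the objects of finite length in $\mathcal R_\varphi$ form a semisimple module category over $\operatorname{Rep}S_\varphi$. We call the sets of simple objects of its indecomposable summands the *Hecke orbits*.

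By [Os], the summand of an orbit $\Omega$ is the category of projective representations of a subgroup $H_\Omega\subset S_\varphi$ with a fixed cocycle. Let $d_\pi$ be the dimension of the projective representation attached to $\pi\in\Omega$, and put
$$\Theta_\Omega=\sum_{\pi\in\Omega}d_\pi\Theta_\pi,\qquad f_\Omega=\sum_{\pi\in\Omega}d_\pi f_\pi.$$
Then $\Theta_\Omega(f_\Omega)=\sum d_\pi^2=|H_\Omega|$. The next lemma follows [Fu] and [KV].

**Lemma 6.3.** *The function $\Theta_\Omega$ is constant on elliptic stable conjugacy classes.*

*Proof.* Let $\gamma$ be elliptic with centralizer $T'$. Its stable conjugates $\gamma_\lambda$ are indexed by the classes of $\lambda\in X_*(T')$ in the Galois coinvariants, which form $H^1(F,T')$. The character formula [HKW, Theorem 6.5.2] reads
$$\Theta_{T_V\pi}(\gamma)=\sum_{\lambda\in X_*(T')}\dim V[\lambda]\cdot\Theta_\pi(\gamma_\lambda).$$

It is stated there over $p$-adic fields. We need it only for supercuspidal, hence $\ell$-integral, $\pi$. In that case its proof has three ingredients: the Lefschetz–Verdier formula for v-stacks, the description of the fixed points of $\gamma$ on the affine Grassmannian, and the computation of the local terms of the Satake sheaves by reduction to schemes. None of these uses the characteristic of $F$. In our case the Grassmannian is itself the analytification of an ind-scheme.

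The operator $T_V$ multiplies $\Theta_\Omega$ by $\dim V$. Take for $V$ the adjoint representation, whose weights generate $X_*(T')$. Then $\lambda\mapsto\Theta_\Omega(\gamma_\lambda)$ is harmonic for an irreducible random walk on a finite group. Hence it is constant. ∎

## 7. Whittaker multiplicities and base change

Let $\mathrm{ch}\colon G\to\mathfrak c=G/\!/G$ be the Steinberg map. For $g\in G(E)$ put $\operatorname{Nm}g=g\,\theta(g)\cdots\theta^{d-1}(g)$. Then $\mathrm{ch}(\operatorname{Nm}g)\in\mathfrak c(F)$.

We view test functions as measures. We say that $\tilde f$ on $G(E)\theta$ and $f$ on $G(F)$ *match* if their direct images on the regular semisimple part of $\mathfrak c(F)$ agree. This is equivalent to the usual matching of stable orbital integrals [BHT, §3.1].

Index the non-degenerate characters $\psi_a$ of $N(F)$ by $a\in T_{\rm ad}(F)$. Composing with the trace on each simple root group gives characters of $N(E)$, which we also call $\psi_a$. For $\Pi$ as in Section 6 put $w_\Pi(a)=\operatorname{tr}(\theta\mid\Pi_{N(E),\psi_a})$.

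**Proposition 7.1.** *Let $\Pi$ and $\pi$ be representations of finite length of $G(E)\rtimes\langle\theta\rangle$ and of $G(F)$. Suppose that $\operatorname{tr}(\tilde f\mid\Pi)=c\operatorname{tr}(f\mid\pi)$ for all matching pairs. Suppose also that $w=w_\Pi(a)$ and $k=\dim\pi_{N(F),\psi_a}$ do not depend on $a$. Then $w=ck$.*

The idea of detecting genericity by deep types is due to Rodier [Ro]; see [BHT] for a twisted version with $d\ne p$. We have no exponential map, and $\theta$ may have order $p$. The following two lemmas replace the usual arguments. Let $G_n\subset G(\mathcal O_E)$ be the $n$-th congruence subgroup, and let $\mathfrak p\subset\mathcal O_E$ be the maximal ideal.

**Lemma 7.2.** *Fix $m$ and let $n$ be large. Let $\chi$ be a $\theta$-invariant character of $G_n/G_{n+1}$ that is non-trivial on the simple root groups, and trivial on $T$ and on all other root groups. There are constants $c_a$, almost all zero, such that every $\Pi$ of depth less than $m$ satisfies*
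$$\operatorname{tr}(\theta\mid\Pi^{G_n,\chi})=\sum_ac_a\,w_\Pi(a).$$

*Proof.* We take the $\chi$-part of the resolution of $\Pi$. A facet contributes only if $\chi$ is trivial on the intersection of $G_n$ with its Moy–Prasad group. Write the facet as $g\mathfrak f$, with $g\in G(\mathcal O_E)$ and with $\mathfrak f$ in the sector $\{\alpha\ge0\}$ fixed by $B^-(\mathcal O_E)$.

The group $G(E)_{\mathfrak f,m+}$ contains $G_n\cap B^-$. By the Bruhat decomposition, $B^-$ is the only Borel subgroup over the residue field on whose Lie algebra $\chi$ is trivial. So we may take $g\in N_1$, where $N_i:=N\cap G_i$. The condition on the simple root groups then says that $\mathfrak f$ lies in
$$\mathcal C=\{\alpha\ge n-m\text{ for all simple }\alpha\}.$$

For $\mathfrak f\subset\mathcal C$, the stabilizer $N_{\mathfrak f}$ of $\mathfrak f$ in $N(E)$ is contained in $N':=N_n\prod_{\alpha\text{ simple}}U_\alpha(\mathfrak p^{n-m})$. This group is abelian modulo $N_{n+1}$. As a complex of representations of $N_1\rtimes\langle\theta\rangle$, the $\chi$-part of the resolution is therefore
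$$\operatorname{Ind}_{N'}^{N_1}\bigoplus_{\psi'}X_{\psi'},\qquad X_{\psi'}=\bigoplus_{\mathfrak f\subset\mathcal C}(\Pi_{\mathfrak f})_{N_{\mathfrak f},\psi'},$$
where $\psi'$ runs over the characters of $N'$ extending $\chi|_{N_n}$.

If $\psi'$ is the restriction of some $\psi_a$, then $X_{\psi'}$ is the complex of $(N(E),\psi_a)$-coinvariants of the resolution. Indeed, the apartment is a fundamental domain for $N(E)$, and its facets outside $\mathcal C$ contribute zero. So the trace of $\theta$ on the homology of $X_{\psi'}$ is $w_\Pi(a)$.

In the formula for the trace of $\theta$ on the induced representation, only $\theta$-invariant $\psi'$ occur. The coefficient of $\psi'$ is, up to a volume,
$$\int\psi'(u^{-1}\theta(u))\,du,$$
taken over all $u\in N_1$ with $u^{-1}\theta(u)\in N'$. It does not depend on $\Pi$.

Suppose that $\psi'$ is not the restriction of any $\psi_a$. Then $\psi'(U_\alpha(x))\ne1$ for a simple $\alpha$ and an $x\in\mathfrak p^{n-m}$ of trace zero. Write $x=\theta(y)-y$ with $y\in\mathfrak p^{n-m-C}$, where $C$ depends only on $E/F$. The substitution $u\mapsto uU_\alpha(y)$ multiplies the integral by $\psi'(U_\alpha(x))$, because all commutators that arise lie in $N_{n+1}$. So the coefficient vanishes. ∎

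**Lemma 7.3.** *There is an $F$-analytic map $\nu$ from a neighborhood of $1$ in $G(E)$ to $G(F)$ with $\nu(1)=1$, with derivative $\operatorname{Tr}_{E/F}$ at $1$, and with $\mathrm{ch}(\nu(g))=\mathrm{ch}(\operatorname{Nm}g)$.*

*Proof.* We may assume that $G$ is almost simple. Let $\mathcal S\cong\mathfrak c$ be Steinberg's section for a bipartite Coxeter element $w$.

We first check that the conjugation map $G_{\rm ad}\times\mathcal S\to G$ is smooth. The map $B_{\rm ad}\times\mathcal S\to BwB$ is an isomorphism, by [HL] and because $1-w$ maps $T_{\rm ad}$ isomorphically onto $T$. So a covector $\xi$ at $s\in\mathcal S$ that kills the image of the derivative is fixed by $s$ and vanishes on $\operatorname{Lie}B$. It then vanishes on the Lie algebras of all $s^kBs^{-k}$, and of all Borel subgroups on minimal galleries between consecutive ones. The concatenated gallery has type $www\cdots$, which begins with a reduced word for the longest element. Thus $\xi$ vanishes on two opposite Borel subalgebras, and $\xi=0$.

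Consequently the centralizer of $\mathcal S$ in $G_{\rm ad}$ is a smooth commutative group scheme $J$ over $\mathfrak c$. As in [Ng, Lemme 2.1.1], there is an equivariant homomorphism from $\mathrm{ch}^*J$ to the universal centralizer in $G_{\rm ad}$. It exists over the regular locus by descent, and it extends because the complement has codimension at least two.

Let $\iota$ be the tautological section of $J$. Its value at $\mathrm{ch}(1)$ is unipotent, so has $p$-power order. If $d\ne p$, put $e=1$ and $E'=E$. If $d=p$, let $e$ be that order, and embed $E$ in a cyclic extension $E'/F$ of degree $de$ by Artin–Schreier–Witt theory. In both cases the value of $\iota^e$ at $\mathrm{ch}(1)$ is a norm from $E'$. The norm map of $J$ is smooth. So near $\mathrm{ch}(1)$ there is an $F$-analytic section $\kappa$ with values in $J(E')$ whose norm is $\iota^e$.

Let $\theta'$ be a generator of $\operatorname{Gal}(E'/F)$ lifting $\theta$. For $g$ near $1$ put $x=\operatorname{Nm}g$, and let $\kappa_x\in G_{\rm ad}(E')$ be the image of $\kappa(\mathrm{ch}(x))$ in the centralizer of $x$. By equivariance $\kappa_1$ is central, hence trivial.

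The element $g\theta'$ commutes with $x$ and conjugates $\kappa_x$ to $(\theta'\kappa)_x$. Therefore $(\kappa_x^{-1}g\theta')^{de}=x^{-e}x^e=1$. So $\kappa_x^{-1}g$ is a cocycle close to $1$. The variety of cocycles is the homogeneous space $(\operatorname{Res}_{E'/F}G_{\rm ad})/G_{\rm ad}$. Hence $\kappa_x^{-1}g=h\,\theta'(h)^{-1}$, where $h$ is analytic in $g$ and $h(1)=1$.

Then $\nu(g):=h^{-1}xh$ is fixed by $\theta'$. At $g=1$ it has the same derivative as $\operatorname{Nm}$. ∎

*Proof of Proposition 7.1.* Choose $n'$ large, and let $n$ be maximal such that the trace maps $\mathfrak p^n$ onto $z^{n'}\mathcal O_F$. The map $\nu$ sends $G_n$ onto the $n'$-th congruence subgroup of $G(F)$ and preserves normalized Haar measures. It induces the trace on the quotients by the next congruence subgroups.

Let $\chi_F$ be a character as in Lemma 7.2 for $F$ and $n'$, and put $\chi=\chi_F\circ\operatorname{Tr}$. Let $f$ be the idempotent of $\chi_F$, and let $\tilde f$ be the idempotent of $\chi$ times $\theta$. By Lemma 7.3 they match.

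Let $I_E$ and $I_F$ be the principal series induced from the trivial character. Both have all Whittaker traces equal to $1$. By parabolic descent, $\operatorname{tr}(\tilde f\mid I_E)=\operatorname{tr}(f\mid I_F)$. This number is positive, because $\chi_F$ is trivial on the stabilizer of $B^-$.

Lemma 7.2, applied to $E/F$ and to the trivial extension, gives
$$\operatorname{tr}(\tilde f\mid\Pi)=w\operatorname{tr}(\tilde f\mid I_E),\qquad\operatorname{tr}(f\mid\pi)=k\operatorname{tr}(f\mid I_F).$$
Hence $w=ck$. ∎

## 8. The comparison of trace formulas

In this section we fix a cyclic extension $L/K$ of function fields, of prime degree and with generator $\theta$. We also fix four places $x_1,\dots,x_4$ of $K$ that split in $L$. We call a test function $f=\bigotimes f_x$ *admissible* if

- $f_{x_1}$ is the Euler–Poincaré function, that is, the function of Lemma 6.2 for the trivial representation,
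- $f_{x_2}$ is spherical, with Satake transform vanishing on $\mathcal Y$,
- $f_{x_3}$ is a cusp form,
- $f_{x_4}$ is supported on the elliptic set.

A *transfer* of $f$ is a function $\tilde f$ on $G(\mathbb A_L)\theta$ that matches $f$ at every place. At split places we require $\tilde f_x$ to be the tensor product of $f_x$ with idempotents of compact open subgroups under which $f_x$ is bi-invariant. At almost all places we take the unit elements. These match by [Ko1], whose proof rests only on Lang's theorem and is valid in equal characteristic.

We write $SO_a$ for the stable orbital integral over $a\in\mathfrak c$. The use of $f_{x_1}$ for stabilization is taken from [Ko2].

**Proposition 8.1.** *Let $f$ be admissible.*

*(a) The trace of $f$ on the cusp forms is a finite sum $\sum_ac_a\prod_xSO_a(f_x)$. Here $a$ runs over the points of $\mathfrak c(K)$ that are elliptic at $x_1$, and the constants $c_a>0$ do not depend on $f$.*

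*(b) If $\tilde f$ is a transfer of $f$ and $\sigma$ is dense, then $\operatorname{tr}(f\mid\mathfrak A_\sigma)=\operatorname{tr}(\tilde f\mid\mathfrak A_{\sigma|L})$.*

*Proof.* By the conditions at $x_3$ and $x_4$, the simple trace formula of Deligne and Kazhdan applies to $f$ and to $\tilde f$. Each trace on the cusp forms is a finite sum of elliptic orbital integrals, weighted by the volumes of the centralizers.

We treat both sums at once. Let $H$ be $G$ or $\operatorname{Res}_{L/K}G$. The fiber $X_a$ of $G$, respectively of $H\theta$, over $a\in\mathfrak c(K)$ is a homogeneous space under $H$. Its stabilizer is a torus $T_a$, the same in both cases. By Lemma 6.2 we may assume that $T_a$ is anisotropic at $x_1$.

Then $H^1(K,X^*(T_a))$ injects into the local group at $x_1$. By Poitou–Tate duality this has two consequences. First, $H^2(K,T_a)$ satisfies the Hasse principle. Second, the map
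$$H^1(K,T_a)\to\bigoplus_{x\ne x_1}H^1(K_x,T_a)$$
is surjective, with kernel of some finite order $k_a$.

The local and global $H^1$ of $H$ vanish, by the theorems of Bruhat–Tits and Harder. So $X_a$ has a rational point as soon as it has points everywhere locally. Its rational orbits, local or global, form a torsor under the corresponding $H^1$ of $T_a$. The orbital integrals of $f_{x_1}$ are constant on the stable class. The contribution of $a$ is therefore the product of the local stable orbital integrals times
$$c_a=k_a\,|H^1(K_{x_1},T_a)|^{-1}\operatorname{vol}\bigl(T_a(K)\backslash T_a(\mathbb A)\bigr).$$
This proves (a), and it shows that $f$ and $\tilde f$ have the same trace on the cusp forms.

We now vary the spherical functions at almost all split places. The spaces of cusp forms of a fixed level are finite-dimensional, so we may separate the systems of eigenvalues. The places of $L$ that are split over $K$ have density one. Hence the system of $\sigma$ singles out $\mathfrak A_{\sigma|L}$ over $L$, and the extensions of $\sigma|_L$ over $K$. The centralizer of $\sigma|_L$ is trivial, so $\sigma$ is the only extension. ∎

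## 9. The fibers of the parametrization

**Theorem 9.1.** *Let $F$ be a local field of characteristic $p>0$, let $G$ be a split connected reductive group over $F$, and let $\varphi$ be an elliptic parameter of some irreducible representation of $G(F)$.*

*(a) For each Whittaker datum there is exactly one generic irreducible representation $\pi_1$ with parameter $\varphi$.*

*(b) The map $\delta\mapsto\mathrm{Act}_\delta\pi_1$ is a bijection from $\operatorname{Irr}(S_\varphi/Z(\hat G))$ to the set of all irreducible representations of $G(F)$ with parameter $\varphi$.*

*Proof.* We prove $\mathrm P(G,\varphi)$ for all $F$ and $G$, by induction on the order of the image of $\varphi$ in $\hat G_{\rm ad}$. If this image is trivial, then $G$ is a torus and the assertion is class field theory. By Lemma 5.1 we may assume that $G$ is semisimple and simply connected.

In Step 1 we set up a base change. In Step 2 we show that there is only one Hecke orbit, and in Step 3 we obtain a character identity up to a constant. Step 4 computes the constant in two ways.

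**1.** The group $\varphi(W_F)$ is finite and solvable. Choose a cyclic extension $E/F$ of prime degree such that $\varphi(W_E)$ is smaller. By induction, Proposition 5.2 applies to $\varphi_E$ unless $\mathcal R_{\varphi_E}=0$. Let $\widetilde\Theta$ be as in Proposition 5.3, with the convention that $\widetilde\Theta=0$ if $\mathcal R_{\varphi_E}=0$.

Let $K=\mathbb F_q(t)$, and let $v$ and $x_3$ be rational places. We identify both completions with $F$. By the Grunwald–Wang theorem there is a cyclic extension $L/K$ of the same degree that gives $E/F$ at $v$ and splits at $x_3$. Choose further split places $x_1,x_2,x_4,x_5$. Below, $f^v$ denotes an admissible function away from $v$ together with a transfer $\tilde f^v$.

We claim: *if $f_v$ has a non-zero elliptic stable orbital integral, then for some $f^v$ the trace of $f_vf^v$ on the cusp forms is non-zero.*

Take $f_{x_2}\ne0$, and take $f_{x_3}=f_\Omega$ for some Hecke orbit $\Omega$. By Lemmas 6.1 to 6.3, each of $f_v$, $f_{x_1}$, $f_{x_2}$, $f_{x_3}$ has non-zero stable orbital integrals on a non-empty open set. By strong approximation on the affine space $\mathfrak c$, there is an $a\in\mathfrak c(K)$ such that

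- $a$ lies in these four open sets,
- $a$ is elliptic at $x_4$, and is a norm at the places other than $v$ that ramify in $L$,
- $a$ is integral at all remaining places except $x_5$.

At those remaining places take the unit elements. Their stable orbital integrals at $a$ are positive, because Steinberg's section is integral. At $x_4$, at $x_5$ and at the ramified places other than $v$, take matching non-negative functions with regular semisimple support over small neighborhoods of $a$. If the neighborhoods are small enough, only $a$ contributes to Proposition 8.1(a). This proves the claim.

**2.** Every elliptic point of $\mathfrak c(F)$ is a norm, since $H^2$ of an anisotropic torus and $H^1(E,G)$ vanish. So every test function $h$ supported on the elliptic set matches a function $\tilde h$ with elliptic support, and conversely. Suppose that $\widetilde\Theta(\tilde h)=0$.

Let $h_\varphi$ be the projection of $h$ to the supercuspidal blocks with parameter $\varphi$. The trace of $h_\varphi f^v$ on the cusp forms is $\sum_\sigma\operatorname{tr}(hf^v\mid\mathfrak A_\sigma)$, summed over all $\sigma$ with $\sigma|_{W_F}\cong\varphi$.

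By Casselman's theorem, a unitary irreducible representation on which $f_{x_1}$ has non-zero trace has the parameter of the Steinberg representation. So only dense $\sigma$ contribute, by Lemma 3.1. By Propositions 8.1(b) and 5.3(c), each term is a multiple of $\widetilde\Theta(\tilde h)=0$.

By Step 1, the elliptic stable orbital integrals of the cusp form $h_\varphi$ therefore vanish. Lemmas 6.1 and 6.3 give $\Theta_\Omega(h)=\Theta_\Omega(h_\varphi)=0$ for every Hecke orbit $\Omega$.

We conclude that on the elliptic set every $\Theta_\Omega$, composed with the norm, is a multiple of $\widetilde\Theta$. By Lemma 6.1 there is only one orbit $\Omega$. In particular the fiber is finite. Moreover, there is a constant $c\ne0$ with
$$\widetilde\Theta(g\theta)=c\,\Theta_\Omega(\gamma)\qquad\text{whenever }\gamma\text{ is elliptic and }\mathrm{ch}(\gamma)=\mathrm{ch}(\operatorname{Nm}g).\tag{9.1}$$

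**3.** Apply Step 1 to $f_v=f_\Omega$. We obtain $f^v$ and a dense $\sigma$ with $\sigma|_{W_F}\cong\varphi$ such that the distribution $f_v\mapsto\operatorname{tr}(f_vf^v\mid\mathfrak A_\sigma)$ is non-zero. It is a linear combination of the $\Theta_\pi$ with $\pi\in\Omega$.

By Propositions 8.1(b) and 5.3(c), it agrees on matching functions with $\lambda\widetilde\Theta$ for some $\lambda$. By (9.1) and Lemma 6.1 it equals $\lambda c\,\Theta_\Omega$. So $\lambda\ne0$, and
$$\widetilde\Theta(\tilde f)=c\,\Theta_\Omega(f)\qquad\text{for all matching }\tilde f\text{ and }f.\tag{9.2}$$

**4.** Over an elliptic point of $\mathfrak c(F)$ with torus $T'$, the ordinary and the twisted stable class both consist of $|H^1(F,T')|$ classes. By Lemma 6.2(b) and (9.1), the function $f_{\widetilde\Pi}$ therefore matches $\bar cf_\Omega$. We insert this pair in (9.2) and use Lemma 6.2(a) and Proposition 5.3(b). This gives
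$$|S_\varphi|=|c|^2\,|H_\Omega|.\tag{9.3}$$

Next we check that both distributions in (9.2) are invariant under $G_{\rm ad}(F)$. For $\Theta_\Omega$ this follows from Lemmas 6.1 and 6.3. The group $G_{\rm ad}(K)$ acts on $\mathfrak A_{\sigma|L}$ and commutes with $\theta$. So it preserves the span of the distributions in Proposition 5.3(c), which is $\mathbb C\widetilde\Theta$ by Step 3. It acts trivially on this line by (9.1), and it is dense in $G_{\rm ad}(F)$.

Hence the Whittaker traces on both sides do not depend on $a$, and Proposition 7.1 applies. With Proposition 5.3(a) it gives
$$1=ck,\qquad k=\sum_{\pi\in\Omega\text{ generic}}d_\pi.$$
So $k$ is a positive integer, and (9.3) becomes $|H_\Omega|=k^2|S_\varphi|$. Since $H_\Omega\subset S_\varphi$, we get $k=1$ and $H_\Omega=S_\varphi$.

Thus there is exactly one generic member $\pi_1$, and it corresponds to a one-dimensional projective representation. So the cocycle is trivial, and $\delta\mapsto\mathrm{Act}_\delta\pi_1$ is an equivalence of module categories. ∎

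**Remark 9.2.** The proof gives $c=1$. Once the theorem is known, Steps 1 to 4 apply to every cyclic extension $E/F$ of prime degree. So for simply connected $G$, equation (9.2) is the Whittaker normalized base change identity for the packet of $\varphi$, also when $E/F$ is wildly ramified.

## 10. Cohomology

In this section $G$ is any split connected reductive group. Let $b$ be basic, let $\mu$ be a dominant coweight, and let $(\breve{\mathcal M}^U)_{U\subset G(F)}$ be the tower of [HV] attached to $b$ and the Schubert variety of $\mu$. Let $\mathrm{IC}$ be its self-dual intersection complex. For minuscule $\mu$ this is $\overline{\mathbb Q}_\ell[n](n/2)$, where $n$ is the dimension. For an irreducible representation $\rho$ of $J_b(F)$ put
$$R\Gamma(b,\mu)[\rho]=\varinjlim_UR\operatorname{Hom}_{J_b(F)}\bigl(R\Gamma_c(\breve{\mathcal M}^U,\mathrm{IC}),\rho\bigr).$$

By [HV, Theorem 8.1] the tower parametrizes level structures on the universal local system over the admissible locus. So it is the tower used in [FS, IX.3]; see also [LH1, §4]. By [FS, IX.3] and adjunction, compare [HKW, §6.4], we have
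$$R\Gamma(b,\mu)[\rho]=j^*T_{r_\mu}i_{b*}\rho.\tag{10.1}$$
Here $i_b$ is the inclusion of the stratum of $b$, and $r_\mu$ has highest weight $\mu$. We fix the sign of the bound so that $r_\mu$, rather than its dual, appears in (10.1).

**Theorem 10.1.** *Let $\varphi$ be elliptic with $\Pi_\varphi\ne\emptyset$, and fix a Whittaker datum.*

*(a) There is a unique generic irreducible representation $\pi_1$ of $G(F)$ with parameter $\varphi$. For $\delta\in\operatorname{Irr}(S_\varphi)$ the sheaf $\mathrm{Act}_\delta\pi_1$ is an irreducible representation $\pi_\delta$, placed in degree $0$ on the basic stratum $b_\delta$ determined by the central character of $\delta$. The map $\delta\mapsto(b_\delta,\pi_\delta)$ is a bijection from $\operatorname{Irr}(S_\varphi)$ to $\Pi_\varphi$.*

*(b) For every $\varepsilon\in\operatorname{Irr}(S_\varphi)$ and every $\mu$, the complex $R\Gamma(b_\varepsilon,\mu)[\pi_\varepsilon]$ is concentrated in degree $0$. As a representation of $G(F)\times W_F$ it is*
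$$\bigoplus_{\delta\in\operatorname{Irr}(S_\varphi/Z(\hat G))}\pi_\delta\boxtimes\operatorname{Hom}_{S_\varphi}\bigl(\delta,\ \varepsilon\otimes(r_\mu\circ\varphi)\bigr).$$

**Remark 10.2.** After relabeling by $\delta\mapsto\delta^\vee$, assertion (b) is the formula conjectured by Kottwitz. The sum $\bigoplus_\delta i_{b_\delta!}\pi_\delta\otimes\delta^\vee$ is the Hecke eigensheaf predicted by Fargues; see [FS, X.2].

*Proof.* The $\mathcal O$-linear sheaves with parameter $\varphi$ form a product of copies of the derived category of $\mathcal O$, indexed by $\Pi_\varphi$. For irreducible $\delta$, the functor $\mathrm{Act}_\delta$ translates the components of $\mathrm{Bun}_G$ according to the central character of $\delta$. It is conservative, because $\delta^\vee\otimes\delta$ contains the trivial representation.

So every member of $\Pi_\varphi$ can be moved to the stratum $j$, and Theorem 9.1 applies. Moving back shows that every member occurs in some $\mathrm{Act}_\delta\pi_1$.

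Let $Q$ be the projective cover of $\pi_1$. Then $\mathrm{Act}_\delta Q$ is a perfect complex with fiber $\mathrm{Act}_\delta\pi_1$. By adjunction and Theorem 9.1,
$$R\operatorname{Hom}_{\mathcal O}(\mathrm{Act}_\delta Q,\mathrm{Act}_{\delta'}\pi_1)=\operatorname{Hom}_{S_\varphi}(\delta,\delta').$$
Hence $\mathrm{Act}_\delta\pi_1$ is an irreducible representation $\pi_\delta$ placed in some degree $n(\delta)$, and the pairs $(b_\delta,\pi_\delta)$ are distinct.

It remains to see that $n(\delta)=0$. Let $(\varphi',\pi_1',\delta')$ be a second set of data such that $\delta$ and $\delta'$ have opposite central characters. Unramified twists do not change the degrees. So by Lemma 3.2 we may assume that $\pi_1\boxtimes\pi_1'$ occurs in some $\mathfrak A_\sigma$ with $\sigma$ dense, at two rational places of $\mathbb F_q(t)$.

By Proposition 3.3 and adjunction, there is a non-zero map of degree $0$ from $\mathrm{Act}_\delta Q\boxtimes\mathrm{Act}_{\delta'}Q'$ to the completion of $\mathcal I$ at $(\varphi,\varphi')$. On the basic strata $\mathcal I$ lies in degree $0$. Therefore $n(\delta)+n(\delta')=0$. It follows that $n(\delta)$ depends only on $b_\delta$, and not on $\varphi$ or on the Whittaker datum.

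Verdier duality commutes with $T_{r_\mu}$ and carries $\pi_1$ to $\pi_1^\vee$, which is generic for $\psi^{-1}$ and has an elliptic parameter. So $n(\delta)=-n(\delta)$. This proves (a).

On the residual gerbe of $\varphi$, the bundle $r_\mu\otimes\varepsilon$ decomposes as $\bigoplus_\delta\delta\otimes\operatorname{Hom}_{S_\varphi}(\delta,\varepsilon\otimes r_\mu)$, and $W_F$ acts on the second factors through $\varphi$. We let this bundle act on $\pi_1$ and restrict to the stratum $j$. Since $i_{b*}\pi_\varepsilon=i_{b!}\pi_\varepsilon$ for $b=b_\varepsilon$, assertion (b) follows from (10.1). ∎
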